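\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\smsh}{\wedge}
\DeclareMathOperator{\Sym}{Sym}

\title{Smith--Toda Complexes at $k\geq 2\sqrt{p-1}-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Smith--Toda complex $V(k)$ does not exist at the prime $p$ when $(k+1)^2\geq 4(p-1)$. This replaces Nave's linear bound $k\geq (p+1)/2$ by a bound of order $\sqrt{p}$. More precisely, for $R$ a higher real $K$-theory of height $p-1$, we prove that a $v_m$-map between Smith--Toda complexes would produce a non-zero class in a homotopy group of $R\smsh V(m-1)$ which the cell structure of $V(m-1)$ forces to vanish.
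\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and work $p$-locally. A \emph{Smith--Toda complex} $V(k)$ is a finite spectrum whose mod $p$ cohomology is free over the exterior algebra $E(Q_0,\ldots,Q_k)$ of Milnor primitives on one generator of degree zero. Equivalently,
\[BP_*V(k)\cong BP_*/(p,v_1,\ldots,v_k)\]
(see \cite{toda,nave}). These are the smallest possible complexes of type $k+1$, and the problem of deciding at which primes they exist goes back to Smith \cite{smith} and Toda \cite{toda}.

The complex $V(0)$ is the Moore spectrum. For $k=1,2,3$, work of Adams, Smith and Toda shows that $V(k)$ exists when $p>2k$. This condition is sharp in those cases: $V(1)$ does not exist at $p=2$, Toda showed that $V(2)$ does not exist at $p=3$, and Ravenel \cite[Chapter 7]{green} showed that $V(3)$ does not exist at $p=5$. The strongest general obstruction that we know of is due to Nave \cite{nave}. He proved that, for $p\geq 7$, there is no $V((p+1)/2)$, and that $V((p-1)/2)$ cannot be a ring spectrum. So $p>2k$ is necessary for every $k$. This leaves open whether it is also sufficient and, more broadly, whether the least prime at which $V(k)$ exists can grow linearly with $k$.

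In this paper, we show that the answer to both questions is no. The least such prime grows at least quadratically. Our results concern non-existence only. We do not decide whether $V(k)$ exists for $k\geq 4$ at the primes which remain.

\subsection*{Statement of the results}

\begin{thm}\label{main}
If $V(k)$ exists at the prime $p$, then $(k+1)^2<4(p-1)$.
\end{thm}

For $p\leq 5$, this restates the results recalled above, so we will prove it for $p\geq 7$. For $k\leq 3$, the inequality selects exactly the primes at which $V(k)$ exists. The theorem improves on Nave's at every prime $p\geq 13$. The following table gives the least $k$ for which $V(k)$ is ruled out.
\[
\begin{array}{c|cccccccc}
p & 7&11&13&17&19&23&101&1009\\ \hline
\text{Nave} & 4&6&7&9&10&12&51&505\\
\text{Theorem \ref{main}} & 4&6&6&7&8&9&19&63
\end{array}
\]

\begin{cor}
The condition $p>2k$ does not imply that $V(k)$ exists. For example, there is no $V(6)$ at $p=13$.
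\end{cor}

The same argument restricts multiplications.

\begin{thm}\label{ring}
Let $p\geq 7$. If $V(k)$ exists and admits a unital multiplication, then $(k+2)^2<4(p-1)$.
\end{thm}

Our strategy resembles, notably in its use of edge homomorphisms, the one by which Beaudry \cite{beaudry} disproved the strong chromatic splitting conjecture at $n=p=2$. There, a conjectured decomposition predicts that a homotopy group is zero. One passes to homotopy fixed points for finite subgroups of the Morava stabilizer group and inverts a periodicity class. A finite algebraic resolution then exhibits an unexpected class, and edge homomorphisms carry that class into homotopy. Here, the decomposition is the cell structure of a Smith--Toda complex, the periodicity class is $\beta_1$, and Koszul complexes take the place of the duality resolution.

In outline, the proof goes as follows. Let $E$ be Morava $E$-theory of height $p-1$, let $G=C_p\times\mu_{p-1}$ and let $R=E^{hG}$. Let $I_m=(p,v_1,\ldots,v_{m-1})$ and let $K_m$ be the indecomposable representation of $C_p$ of dimension $m$ in characteristic $p$. A Koszul complex identifies the Tate cohomology of $C_p$ with coefficients in $E_*/I_m$ with that of the exterior powers $\Lambda^rK_m$. The lowest vector of $\Lambda^rK_m$ gives a non-zero class when $m=r$, but it is a norm once $r(m-r)\geq p-1$. So, for some intermediate $m$, it gives a non-zero class of the form $v_my$. In Proposition \ref{prop:key}, we isolate two families of bidegrees for $R\smsh V(m-1)$. In the first, the homotopy groups vanish. In the second, the edge homomorphism is onto. We can place $v_my$ in the first family and $y$ in the second, so $v_m$ cannot be induced by a map of spectra.

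The use of $R$ to obstruct Smith--Toda complexes, and the idea of bounding $\pi_*(R\smsh V)$ one cell at a time, are due to Nave. His obstruction is the class $v_m^2$ for $m=(p+1)/2$, which corresponds to $r=2$. What is new here is the surjectivity of the edge homomorphism, which gives access to all $r$, together with the calculation in $\Lambda^rK_m$ for $r$ close to $\sqrt{p}$.

\subsection*{Organization of the paper}
In Section \ref{sec:ss}, we recall the spectral sequence for $R$ and set up its edge homomorphism. In Section \ref{sec:alg}, we compute the cohomology of $C_p$ with coefficients in $E_*/I_m$. In Section \ref{sec:top}, we study the homotopy of $R\smsh V(m-1)$. In Section \ref{sec:main}, we prove Theorems \ref{main} and \ref{ring}.

\section{The Hopkins--Miller Spectral Sequence and its Edge Homomorphism}\label{sec:ss}

From now on, $p\geq 7$, $n=p-1$, $q=2p-2$ and $\F=\F_{p^n}$. Let $\W$ be the Witt vectors on $\F$ and let $E$ be the Lubin--Tate spectrum of the Honda formal group of height $n$, so that
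\[E_*=\W[\![u_1,\ldots,u_{n-1}]\!][u^{\pm1}],\qquad |u|=-2,\qquad v_i=u_iu^{1-p^i}.\]
We write $\mm=I_n$. The degree of $v_m$ is $qw_m$, where $w_m=1+p+\cdots+p^{m-1}$. Note that
\begin{equation}\label{wm}
w_m\equiv p+1 \pmod{p^2}\qquad\text{for } m\geq 2.
\end{equation}

The Morava stabilizer group contains an element $\zeta$ of order $p$. Since $\zeta-1$ has valuation $1/n$, the value $t_1(\zeta)$ is a unit. Let $G=C_p\times \mu_{p-1}$ be generated by $\zeta$ and the central $(p-1)$st roots of unity, and let $R=E^{hG}$. For a finite spectrum $Y$, define
\[H^{s,w}(Y)=H^s(G,E_{qw}Y),\qquad \Pi^{s,w}(Y)=\pi_{qw-s}(R\smsh Y).\]

We will need the following computation. It is published in Nave \cite[Section 2]{nave}; see also \cite{heard} and \cite[Section 2]{bobkova}. The differentials are usually written for a maximal finite subgroup, in terms of a class $\Delta$ which restricts to $D^n$.

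\begin{thm}[Hopkins, Miller]\label{HM}
The spectral sequence $H^s(G,E_t)\Rightarrow\pi_{t-s}R$ is $\W$-linear and vanishes unless $q$ divides $t$. Modulo transfers, which are permanent cycles of filtration zero, its $E_2$-term is
\[\F[\alpha,\beta,D^{\pm1}]/(\alpha^2).\]
Here $\alpha\in H^{1,1}(S^0)$ and $\beta\in H^{2,p}(S^0)$ are the images of $\alpha_1$ and $\beta_1$, and $D\in H^{0,p}(S^0)$ is a unit. Up to units, the differentials are generated by
\[d_{2n+1}(D^n)=\alpha\beta^n,\qquad d_{2n^2+1}(\alpha D^{n^2})=\beta^{n^2+1}.\]
The classes $\beta$, $D^{\pm p}$ and $\alpha D^i$ for $i\not\equiv1 \pmod p$ are permanent cycles. In positive filtration, the $E_\infty$-term has an $\F$-basis consisting of
\[\beta^aD^{pi}\quad(1\leq a\leq n^2)\qquad\text{and}\qquad\alpha\beta^aD^i\quad(0\leq a<n,\ i\not\equiv 1 \bmod p).\]
\end{thm}

Call a finite spectrum $Y$ \emph{sparse} if $BP_*Y$ is concentrated in degrees divisible by $q$. For such $Y$, we have $H^{s,w}(Y)=H^s(C_p,E_{qw}Y)$. For $s>0$, this is a Tate cohomology group. Since $\beta$ is a unit in $\Hh^*(C_p,E_*)$, multiplication by $\beta$ is an isomorphism on these groups.

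Let $Y$ be sparse and let $Z=(E\smsh Y)^{h\mu_{p-1}}$. Then $Z^{hC_p}\simeq R\smsh Y$, and the homotopy groups of $Z$ are the groups $E_{qw}Y$. Suppose that $0\leq s<q$. The spectrum $(\tau_{<qw}Z)^{hC_p}$ has no homotopy above degree $qw-q$, so
\[\pi_{qw-s}(\tau_{\geq qw}Z)^{hC_p}\cong\Pi^{s,w}(Y).\]
Mapping $\tau_{\geq qw}Z$ to its bottom homotopy group defines the \emph{edge homomorphism}
\[h\colon\Pi^{s,w}(Y)\longrightarrow H^{s,w}(Y),\qquad 0\leq s<q.\]

\begin{rem}\label{rem:edge}
The map $h$ is natural and $\W$-linear, and its image consists of the permanent cycles. As long as $s$ stays below $q$, it has two further properties.

First, it respects pairings $Y\smsh Y'\to Y''$ of sparse spectra, because the Whitehead tower is multiplicative.

Second, let $Y'\to Y''\to Y$ be a cofiber sequence of sparse spectra. It is short exact in $E$-homology, so the truncations above again form cofiber sequences. Hence, up to sign, $h$ maps the exact sequence
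\[\Pi^{s,w}(Y')\to\Pi^{s,w}(Y'')\to\Pi^{s,w}(Y)\to\Pi^{s+1,w}(Y')\to\Pi^{s+1,w}(Y'')\]
to the corresponding exact sequence in cohomology.
\end{rem}

Since $D^p$ is a periodicity class, only the residue of $w$ modulo $p^2$ will matter. The following coordinates are adapted to (\ref{wm}).

\begin{defn}
Let $j$ and $\phi$ be integers. The bidegree $(s,w)$ has \emph{type} $(j,\phi)$ if
\[2w\equiv 2j(p+1)+p(s+\phi)\pmod{2p^2}.\]
\end{defn}

This forces $j\equiv w \pmod p$ and $\phi\equiv s\pmod 2$. Once $j$ is chosen, $\phi$ is determined modulo $2p$. Types add under products, and $\beta$ and $D^p$ have type $(0,0)$. If $(s,w)$ has type $(j,\phi)$, then it also has type $(j+p,\phi-2)$, and
\begin{equation}\label{rules}
\begin{array}{lll}
(s+1,w) &\text{has type}& (j,\phi-1),\\
(s,w-1) &\text{has type}& (j-1,\phi+2),\\
(s,w-w_m) &\text{has type}& (j-1,\phi)\quad\text{for } m\geq2.
\end{array}
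\end{equation}

\begin{lem}\label{lem:sphere}
Let $0<s<q$ and let $(s,w)$ have type $(j,\phi)$ with $1-p<j<p$. If $\Pi^{s,w}(S^0)\neq0$, then one of the following holds, with congruences taken modulo $2p$:
\begin{enumerate}
\item $j\leq 0$ and $\phi\equiv0$;
\item $j=1$, $\phi$ is odd and $\phi\not\equiv-1$;
\item $j\geq2$ and $\phi\equiv-2$.
\end{enumerate}
In particular, $\Pi^{s,w}(S^0)=0$ if $\phi-j\in\{-1,-2,-3\}$, and also if $\phi=j$ and $j\neq0,1$.
\end{lem}

\begin{proof}
The stem $qw-s$ is not divisible by $q$, so only classes of positive filtration contribute to it.

Suppose that $\beta^aD^{pi}$ lies in this stem, with $1\leq a\leq n^2$. Then $s$ is even and $a=s/2+nl$ with $0\leq l\leq p-2$. Further,
\[w=pa+p^2i-l\equiv ps/2-l(p+1)\pmod{p^2}.\]
So $(s,w)$ has type $(-l,0)$, or equivalently $(p-l,-2)$. This gives (1) or (3).

Suppose that $\alpha\beta^aD^i$ lies in this stem, with $0\leq a<n$ and $i\not\equiv1\pmod p$. Then $s=2a+1$ and $w=1+pa+pi$. So $(s,w)$ has type $(1,2i-3)$, which gives (2).

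For the last claim, consider $\phi-j$ modulo $2p$. In case (1), it is $-j$, which lies in $[0,p-2]$. In case (3), it lies in $[p-1,2p-4]$. In case (2), it is even and is not congruent to $-2$.
\end{proof}

Let $X$ be the $(p-1)q$-skeleton of a minimal cell structure on $BP$. This is Toda's complex with one cell in each of the dimensions $0,q,\ldots,(p-1)q$. Its $q$-skeleton is the cone $C\alpha_1$. The next fact is well known.

\begin{lem}\label{lem:X}
If $0<s<q$, then $\Pi^{s,w}(X)=0$.
\end{lem}

\begin{proof}
The module $E_*X$ is free over $E_*$ on $1,t_1,\ldots,t_1^{p-1}$. Modulo $\mm$, the element $\zeta$ acts by translating $t_1$ by the unit $\pm t_1(\zeta)$. So, in each even degree, $E_*X/\mm$ is the regular representation of $C_p$. The quotients of the $\mm$-adic filtration of $E_tX$ are tensor products with this representation, so they are finite and free over $\F[C_p]$. Therefore $H^s(C_p,E_tX)=0$ for $s>0$, and $\pi_*(R\smsh X)$ is concentrated in degrees divisible by $q$.
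\end{proof}

\section{The Cohomology of $C_p$ with Coefficients in $E_*/I_m$}\label{sec:alg}

For $1\leq m\leq n$, let $A_m=E_*/I_m$. Let $x=\zeta-1$ and let
\[J=\F[C_p]=\F[x]/(x^p).\]
The norm element of $J$ is $x^{p-1}$. Let $e_i=x^{p-i}$, so that $xe_i=e_{i-1}$ and $xe_1=0$, and let $K_m\subseteq J$ be the span of $e_1,\ldots,e_m$. In this section, $\Hh^*(-)$ denotes the Tate cohomology of $C_p$.

We start from the following result, which can be found in \cite{nave} and is restated in \cite[Section 4]{heard}.

\begin{lem}[Hopkins, Nave]\label{lem:z}
There is a unit $z\in(A_1)_{-2}$ such that $x^{p-1}z=0$ and $z,xz,\ldots,x^{n-1}z$ form a basis of $(A_1)_{-2}/\mm^2$.
\end{lem}

Thus $(A_1)_{-2}/\mm^2$ is a cyclic $\F[x]$-module of dimension $n$. Its maximal submodule consists of the multiples of $\mm$, so every unit of degree $-2$ generates it.

We need a version of $z$ which is compatible with the ideals $I_m$. Call a unit $z\in(A_1)_{-2}$ \emph{$m$-adapted} if $x^{p-i}z\in I_i$ for $1\leq i\leq m$. Such a unit defines an equivariant map
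\[J/K_m\longrightarrow(A_m)_{-2},\qquad 1\longmapsto z.\]
It also defines an invariant unit $d=\prod_{i=0}^{p-1}\zeta^iz$ of degree $-2p$. Multiplication by powers of $d$ identifies $(A_m)_{qw}$ with $(A_m)_{-2j}$ whenever $w\equiv j\pmod p$.

The calculation of the symmetric powers in the next proof is due to Almkvist and Fossum \cite{AF}. We include it since we need its naturality in $m$.

\begin{prop}\label{prop:koszul}
Let $z$ be $m$-adapted and let $0\leq j<p$. There are isomorphisms
\[\Hh^s((A_m)_{-2j})\cong\Hh^s(\Sym^j(J/K_m))\cong\Hh^{s+j}(\Lambda^jK_m).\]
If $z$ is $(m+1)$-adapted, they identify the map induced by $A_m\to A_{m+1}$ with the map induced by $K_m\subseteq K_{m+1}$.
\end{prop}

\begin{proof}
Let $S=\Sym(J/K_m)=\F[y_0,\ldots,y_{p-m-1}]$, where $y_i$ is the image of $x^i$. We map $S$ to $A_m$ by $y_i\mapsto x^iz$, and we also write $d$ for $\prod_i\zeta^iy_0$. This polynomial is monic of degree $p$ in $y_0$. Let $S'\subseteq S$ consist of the polynomials of degree less than $p$ in $y_0$. It is a graded $C_p$-submodule which maps isomorphically to $S/(d)$. Further, $S'_j=S_j$ for $j<p$.

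Let $T$ be the quotient of $\Sym(J)$ by the product of the $p$ linear forms $\zeta^i\in J$. This ring has a basis of monomials in these forms. In positive degrees, $C_p$ permutes the basis freely, since a fixed monomial would be a power of the product. So $T_i$ is a free $\F[C_p]$-module for $i>0$, and $T_0=\F$.

Since $d$ is non-zero in the domain $S$, the elements $e_1,\ldots,e_m,d$ form a homogeneous regular sequence in $\Sym(J)$. Reordering it, we see that $e_1,\ldots,e_m$ is regular on $T$. For every $j\geq0$, we obtain a Koszul resolution
\[0\to\Lambda^jK_m\to\Lambda^{j-1}K_m\otimes T_1\to\cdots\to K_m\otimes T_{j-1}\to T_j\to S'_j\to0.\]
All terms between the two ends are free. Hence
\[\Hh^s(S'_j)\cong\Hh^{s+j}(\Lambda^jK_m),\]
naturally in $m$. In particular, $S'_j$ has trivial Tate cohomology for $j\geq p$.

It remains to compare $S$ with $A_m$. The cyclic module $(A_m)_{-2}/\mm^2$ has dimension $p-m$ and is generated by $z$. So the quotients $x^iz/z$, for $1\leq i<p-m$, are coordinates on the power series ring $(A_m)_0$. Fix $0\leq j<p$. For a monomial $\mu$ of degree $e$ in $y_1,\ldots,y_{p-m-1}$, there are unique integers $0\leq a<p$ and $i\geq0$ with $a+e=j+pi$. In $A_m$,
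\[d^{-i}z^a\mu=z^j\cdot(\mu/z^e)\cdot(z^p/d)^i,\qquad z^p/d\equiv1\pmod{\mm}.\]
As $\mu$ varies, these elements form a topological basis of $(A_m)_{-2j}$. Therefore,
\[(A_m)_{-2j}\cong\prod_{i\geq0}d^{-i}S'_{j+pi}\]
as $C_p$-modules. Only the factor $i=0$ has Tate cohomology. So the map $S_j\to(A_m)_{-2j}$, which is natural in $m$, induces an isomorphism on $\Hh^*$.
\end{proof}

\begin{lem}\label{lem:adapted}
There is an $n$-adapted unit.
\end{lem}

\begin{proof}
The unit of Lemma \ref{lem:z} is $1$-adapted. Suppose that $z$ is $m$-adapted, with $m<n$. By Proposition \ref{prop:koszul}, the group $\Hh^0((A_m)_{-2})\cong\Hh^0(J/K_m)$ is spanned by $x^{p-m-1}z$. The element $v_md^{p^{m-1}}$ has degree $-2$ and is invariant in $A_m$. So there are $c\in\F$ and $f\in(A_1)_{-2}$ such that
\[v_md^{p^{m-1}}\equiv c\,x^{p-m-1}z+x^{p-1}f\pmod{I_m}.\]
In $A_m$, the element $x^{p-1}f$ lies in $\mm^2$ and $v_m$ does not. Hence $c\neq0$.

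Let $z'=cz+x^mf$. This is a unit, because $x^mf\in\mm$. For $i\leq m$, we have $x^{p-i}x^m=0$, so $x^{p-i}z'=c\,x^{p-i}z\in I_i$. Finally, $x^{p-m-1}z'\in I_{m+1}$ by the displayed congruence. Thus $z'$ is $(m+1)$-adapted.
\end{proof}

Fix an $n$-adapted unit, so that Proposition \ref{prop:koszul} applies to all $m\leq n$ at once. The modules $\Lambda^0K_2$, $\Lambda^1K_2$ and $\Lambda^2K_2$ are indecomposable and not free, which gives the following result.

\begin{cor}\label{cor:V1}
Let $s>0$. The group $H^s(C_p,(A_2)_{qw})$ has dimension one over $\F$ if $w\equiv0,1,2\pmod p$, and is zero otherwise.
\end{cor}

The next lemma is the source of the quadratic bound.

\begin{lem}\label{lem:norm}
Let $1\leq r\leq m\leq n$. The class of $e_1\wedge\cdots\wedge e_r$ in $\Hh^0(\Lambda^rK_m)$ is non-zero if $m=r$. It is zero if $r(m-r)\geq p-1$.
\end{lem}

\begin{proof}
The module $\Lambda^rK_r$ is the trivial module $\F$, which proves the first claim.

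In general, $\Lambda^rK_m$ has a basis
\[e_\lambda=e_{1+\lambda_r}\wedge e_{2+\lambda_{r-1}}\wedge\cdots\wedge e_{r+\lambda_1}\]
indexed by the partitions $\lambda$ which fit in an $r\times(m-r)$ rectangle. Since $\zeta e_i=e_i+e_{i-1}$, we have
\[(\zeta-1)e_\lambda=\sum_{\lambda'}e_{\lambda'}+(\text{terms }e_\nu\text{ with }|\nu|\leq|\lambda|-2),\]
where $\lambda'$ runs over the partitions obtained from $\lambda$ by removing one box.

If $r(m-r)\geq p-1$, we can choose $\lambda$ with $|\lambda|=p-1$. Then
\[(\zeta-1)^{p-1}e_\lambda=f^\lambda\,e_1\wedge\cdots\wedge e_r,\]
where $f^\lambda$ is the number of standard Young tableaux of shape $\lambda$. By the hook length formula, $f^\lambda$ divides $(p-1)!$, so it is a unit in $\F$. Hence $e_1\wedge\cdots\wedge e_r$ is a norm.
\end{proof}

Let $k_0$ be the least positive integer such that $(k_0+1)^2\geq4(p-1)$, and let $r=\lfloor(k_0+1)/2\rfloor$. Since $p\geq7$, we have $2\leq r\leq k_0\leq p-2$. Further,
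\[r(k_0+1-r)=\lfloor(k_0+1)^2/4\rfloor\geq p-1.\]

\begin{prop}\label{prop:class}
Let $s>0$ with $s\equiv r\pmod2$, and let $w\equiv r\pmod p$. There is an integer $m$ with $r\leq m\leq k_0$ and a class
\[y\in H^s(C_p,(A_m)_{q(w-w_m)})\]
such that $v_my\neq0$ in $H^s(C_p,(A_m)_{qw})$.
\end{prop}

\begin{proof}
Since $s+r$ is even, Proposition \ref{prop:koszul} gives isomorphisms
\[H^s(C_p,(A_m)_{qw})\cong\Hh^0(\Lambda^rK_m)\]
which are compatible as $m$ varies. For $r\leq m\leq k_0+1$, let $c_m$ correspond to $e_1\wedge\cdots\wedge e_r$. By Lemma \ref{lem:norm}, $c_r\neq0$ and $c_{k_0+1}=0$. Choose $m$ such that $c_m\neq0$ and $c_{m+1}=0$. The short exact sequence
\[0\to\Sigma^{qw_m}A_m\xrightarrow{v_m}A_m\to A_{m+1}\to0\]
shows that $c_m=v_my$ for some $y$.
\end{proof}

\section{The Homotopy of $R\smsh V(m-1)$}\label{sec:top}

Smith--Toda complexes need not be unique, and we do not assume that they are built from self-maps. The following standard observation will suffice.

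\begin{lem}\label{lem:cof}
Let $V$ be a $V(m)$, with $m\geq1$. There is a cofiber sequence
\[\Sigma^{qw_m}V'\xrightarrow{f}V''\to V\]
in which $V'$ and $V''$ are both $V(m-1)$'s, and $f$ induces multiplication by $v_m$ in $BP$-homology.
\end{lem}

\begin{proof}
Give $V$ a minimal cell structure. Its cells correspond to the monomials in $Q_0,\ldots,Q_m$, and $|Q_0\cdots Q_{m-1}|<|Q_m|=qw_m+1$. Let $V''$ be the $qw_m$-skeleton. Its cohomology is $E(Q_0,\ldots,Q_{m-1})$, and the cohomology of $V/V''$ is $Q_mE(Q_0,\ldots,Q_{m-1})$. So $V''$ and $V'=\Sigma^{-qw_m-1}(V/V'')$ are $V(m-1)$'s.

All three spectra are sparse, so the sequence is short exact in $BP$-homology. The image of $f_*$ is then $I_{m+1}/I_m$. After rescaling the generator of $BP_*V'$, the map $f_*$ is multiplication by $v_m$.
\end{proof}

Since $[\Sigma^qV(0),V(0)]\cong\mathbb{Z}/p$, the complex $V(1)$ is unique up to equivalence. We treat it first.

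\begin{lem}\label{lem:vanish}
Let $1\leq s\leq q-4$ and $2-p<j<p$. If $(s,w)$ has type $(j,j-2)$, then $\Pi^{s,w}(V(1))=0$.
\end{lem}

\begin{proof}
The cells of $V(1)$ have dimensions $0$, $1$, $q+1$ and $q+2$. The operation $P^1$ joins the middle two, because $Q_1=P^1Q_0-Q_0P^1$ and there is no $q$-cell. So $V(1)$ has a filtration with quotients $S^0$, $\Sigma C\alpha_1$ and $S^{q+2}$. It suffices to show that the groups
\[\Pi^{s,w}(S^0),\qquad\Pi^{s+1,w}(C\alpha_1),\qquad\Pi^{s+2,w-1}(S^0)\]
are zero. By (\ref{rules}), the first and last are in bidegrees of types $(j,j-2)$ and $(j-1,j-2)$. They vanish by Lemma \ref{lem:sphere}.

The two cells of $C\alpha_1$ contribute $\Pi^{s+1,w}(S^0)$ and $\Pi^{s+1,w-1}(S^0)$ to the middle group. These have types $(j,j-3)$ and $(j-1,j-1)$. By Lemma \ref{lem:sphere}, both vanish unless $j=1$ or $j=2$.

In these two cases, we use the cofiber sequence $C\alpha_1\to X\to X/C\alpha_1$. By Lemma \ref{lem:X}, the group $\Pi^{s+1,w}(C\alpha_1)$ is a quotient of $\Pi^{s,w}(X/C\alpha_1)$. The cells of $X/C\alpha_1$ contribute the groups $\Pi^{s,w-c}(S^0)$ for $2\leq c\leq p-1$. Their types are
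\[(j-c,\ j-2+2c),\qquad\text{where}\quad 1-p<j-c\leq0.\]
The second entry is $2c-1$ if $j=1$, and $2c$ if $j=2$. Neither is divisible by $2p$, so these groups vanish by Lemma \ref{lem:sphere}.
\end{proof}

\begin{lem}\label{lem:onto}
Let $1\leq s\leq q-4$ and $2-p<j<p$. If $(s,w)$ has type $(j,j-1)$, then $h\colon\Pi^{s,w}(V(1))\to H^{s,w}(V(1))$ is surjective.
\end{lem}

\begin{proof}
By Corollary \ref{cor:V1}, the target is zero unless $j\in\{0,1,2\}$, and in those cases it has dimension one. For each of these $j$, we give a class $\theta_j$ in the image of $h$ which has type $(j,j-1)$, has filtration $0$ or $1$, and is non-zero in Tate cohomology. The multiples $\beta^aD^{pi}\theta_j$ then span all the groups in question, and they lie in the image of $h$ by Remark \ref{rem:edge}.

Since $p\geq7$, there is a $V(3)$ by Toda \cite{toda}. Apply Lemma \ref{lem:cof} twice and restrict the maps $f$ to bottom cells. This shows that $v_3\in H^{0,w_3}(V(2))$ and $v_2\in H^{0,w_2}(V(1))$ are in the image of $h$, for a suitable $V(2)$. We write $\delta_i$ for the connecting homomorphism associated to multiplication by $v_i$, where $v_0=p$.

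Let $\theta_0=\delta_2(v_3)\in H^{1,p^2}(V(1))$. It has type $(0,-1)$, and it is in the image of $h$ by Remark \ref{rem:edge}. The congruence
\[\eta_R(v_3)\equiv v_3+v_2t_1^{p^2}-v_2^pt_1\pmod{I_2}\]
shows that, modulo $\mm$, it is represented by the cocycle $t_1^{p^2}$. The group $C_p$ acts trivially on $E_*/\mm$ and $t_1(\zeta)$ is a unit, so $\theta_0\neq0$.

Let $\theta_1=v_2$ and $\theta_2=\alpha D^2v_2$. They have types $(1,0)$ and $(2,1)$. Both are in the image of $h$, because $\alpha D^2$ is a permanent cycle. By the definition of $\beta_1$, the composite $\delta_0\delta_1$ sends them to $\pm\beta$ and $\pm\alpha\beta D^2$. So they are non-zero in Tate cohomology.
\end{proof}

These two properties propagate together to all Smith--Toda complexes in the range we need.

\begin{prop}\label{prop:key}
Let $V$ be a $V(m-1)$, where $2\leq m\leq p-2$. Let $s\geq1$, $s+m\leq q-2$ and $m-p<j<p$.
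\begin{enumerate}
\item[(a)] If $(s,w)$ has type $(j,j-2)$, then $\Pi^{s,w}(V)=0$.
\item[(b)] If $(s,w)$ has type $(j,j-1)$, then $h\colon\Pi^{s,w}(V)\to H^{s,w}(V)$ is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
For $m=2$, these are Lemmas \ref{lem:vanish} and \ref{lem:onto}. Assume the result for $m$. Let $V$ be a $V(m)$, and let $s+m+1\leq q-2$ and $m+1-p<j<p$. Lemma \ref{lem:cof} gives an exact sequence
\[\Pi^{s,w}(V'')\to\Pi^{s,w}(V)\xrightarrow{\partial}\Pi^{s+1,w-w_m}(V')\to\Pi^{s+1,w}(V'').\]
If $(s,w)$ has type $(j,\phi)$, then by (\ref{rules}) the last two terms have types $(j-1,\phi-1)$ and $(j,\phi-1)$. The three terms involving $V'$ and $V''$ are all in the range of the inductive hypothesis.

If $\phi=j-2$, the first and third terms vanish by (a). This proves (a) for $V$.

Now let $\phi=j-1$. Then (b) applies to the first and third terms, and the fourth term vanishes by (a). Take $\xi\in H^{s,w}(V)$. By (b) for $V'$, the class $\delta_m(\xi)$ is $h(\eta)$ for some $\eta\in\Pi^{s+1,w-w_m}(V')$. The map $\partial$ is onto, so Remark \ref{rem:edge} gives an element $\eta'\in\Pi^{s,w}(V)$ such that $\delta_m(h(\eta'))=\delta_m(\xi)$. The difference $\xi-h(\eta')$ therefore comes from $H^{s,w}(V'')$. By (b) for $V''$, it lies in the image of $h$, and hence so does $\xi$.
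\end{proof}

\section{Some Elements Which Cannot Exist}\label{sec:main}

Let $k_0$ and $r$ be as in Section \ref{sec:alg}. Choose $s\in\{1,2\}$ with $s\equiv r\pmod2$, and choose $w$ so that $(s,w)$ has type $(r,r-2)$. Let $m$ and $y$ be given by Proposition \ref{prop:class}. Then $2\leq r\leq m\leq k_0\leq p-2$, and
\[(s+2)+m\leq p+2\leq q-2.\]
So Proposition \ref{prop:key} applies in every bidegree used below. By (\ref{rules}),
\[y\text{ has type }(r-1,r-2),\qquad v_my\text{ has type }(r,r-2).\]

\begin{prop}\label{prop:noVm}
For this value of $m$, there is no $V(m)$.
\end{prop}

\begin{proof}
Suppose that there is one, and let $f\colon\Sigma^{qw_m}V'\to V''$ be as in Lemma \ref{lem:cof}. Both $E_*V'$ and $E_*V''$ are isomorphic to $A_m$. By Proposition \ref{prop:key}(b), there is an element $\widetilde y\in\Pi^{s,w-w_m}(V')$ with $h(\widetilde y)=y$. Then
\[h(f_*\widetilde y)=v_my\neq0.\]
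However, $f_*\widetilde y$ lies in $\Pi^{s,w}(V'')$, which is zero by Proposition \ref{prop:key}(a).
\end{proof}

The main results follow.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $V(k)$ exists and that $(k+1)^2\geq4(p-1)$. Then $k\geq k_0\geq m$. By Lemma \ref{lem:cof}, a skeleton of $V(k)$ is a $V(m)$. This contradicts Proposition \ref{prop:noVm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ring}]
Suppose that $V$ is a $V(k)$ with a unital multiplication and that $(k+2)^2\geq4(p-1)$, so that $k+1\geq k_0$. By Proposition \ref{prop:noVm}, we have $k<m\leq k_0$. Therefore $k=m-1$ and $E_*V\cong A_m$. Since the multiplication is unital, it induces the usual product on $A_m$.

The class $\beta v_m\in H^{2,p+w_m}(V)$ has type $(1,0)$. By Proposition \ref{prop:key}(b), both $\beta v_m$ and $y$ are in the image of $h$. By Remark \ref{rem:edge}, so is their product
\[\beta v_my\in H^{s+2,w+p}(V),\]
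which is non-zero because multiplication by $\beta$ is injective in positive filtration. But $(s+2,w+p)$ has type $(r,r-2)$, so $\Pi^{s+2,w+p}(V)=0$ by Proposition \ref{prop:key}(a). This is a contradiction.
\end{proof}

\end{document}
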